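\documentclass[a4paper,12pt]{article}
\usepackage{amsmath, amsthm, amsfonts, amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{example}{Example}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\nm}[1]{\langle #1\rangle_m}
\newcommand{\sn}[1]{\big\|\,|#1|_\infty\big\|_m}

\begin{document}
\begin{center}
{\Large\bf Strong solutions and random dynamical systems for scalar stochastic equations with distributional drift}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip30pt

{\bf Abstract.} Strong existence and pathwise uniqueness are proved for the stochastic heat equation on a bounded interval with drift in $\mathcal{C}^\alpha$, $\alpha>-3/2$, and for the equation on $\R$ driven by a fractional Brownian motion with $H\le 1/2$ and drift in $\mathcal{C}^\alpha$, $\alpha>\frac12-\frac1{2H}$. These are the ranges in which weak well-posedness was known. The solution can be represented as the envelope of a countable skeleton. The second equation is shown to generate a random dynamical system.

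\section{Introduction}

This paper establishes strong well-posedness for a class of scalar equations with additive Gaussian noise whose drift is a distribution. The model example is the stochastic heat equation
\begin{equation}\label{she}
\partial_tu=\tfrac12\partial_x^2u+b(u)+\dot W,\qquad x\in[0,1],
\end{equation}
with periodic or Neumann boundary conditions. Here $\dot W$ is a space-time white noise and $b$ belongs to the Besov--H\"older space $\mathcal{C}^\alpha=B^\alpha_{\infty,\infty}(\R)$ with $\alpha<0$. A second example is the equation
\begin{equation}\label{sde}
dX_t=b(X_t)\,dt+dB_t,\qquad X_t\in\R,
\end{equation}
where $B$ is a fractional Brownian motion with Hurst index $H\le1/2$. In both cases one replaces $b$ by smooth functions and keeps the noise fixed. The problem is to decide whether the approximate solutions converge on the original probability space, and whether their limit is the only solution.

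When the drift is Lipschitz, solutions depend continuously on the data and are ordered in the same way as the data. The continuity estimates degenerate as the drift becomes singular, but the order survives. Riabov \cite{Riabov} showed, for coalescing flows on $\R$, that order can take the place of continuity. He builds a countable family of trajectories, the skeleton, and defines every other trajectory as a lower envelope of the skeleton. The properties of the envelope are then expressed by shift-invariant pathwise conditions, which gives a cocycle without exceptional sets. We adapt this scheme in section 4 to construct a cocycle for \eqref{sde}. Our proof of well-posedness for \eqref{she} and \eqref{sde} resembles it in relying on order.

The two equations are treated together. Let $E$ be the torus $\mathbb{T}^d$, $d\ge0$, or the interval $[0,1]$ (then $d=1$). Let $P_t$ be the semigroup on $E$ generated by $\frac12\Delta$, with Neumann conditions in the case of the interval. For $d=0$ the space $E$ is a point and $P_t$ is the identity. Fix $T>0$, $H\in(0,1/2]$ and a complete filtered probability space $(\Omega,\F,(\F_t),\PP)$. The noise is a field $V=\{V_t(x):t\in[0,T],\,x\in E\}$ with the following properties.

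{\bf GN1} (regularity) $V$ is a continuous adapted centered Gaussian field, and $V_0=0$.

{\bf GN2} (local nondeterminism) There is $c_0>0$ such that for all $s<t$ and $x\in E$ the variable $V_t(x)$ is the sum of an $\F_s$-measurable variable and a centered Gaussian variable that is independent of $\F_s$ and has variance at least $c_0(t-s)^{2H}$.

{\bf GN3} (constant forcing is admissible) The function $\iota(t,x)=t$ belongs to the Cameron--Martin space of $V$.

Equation \eqref{she} corresponds to $H=1/4$, and equation \eqref{sde} to $d=0$ (section 5). Put
$$
\alpha_0=\frac12-\frac1{2H},\qquad \kappa=\frac{1+H}2 .
$$

The drift $b=b(t,x,z)$ may depend on $(t,x)\in[0,T]\times E$ and is a tempered distribution in $z\in\R$. Let $b_j$, $j\ge0$, be its Littlewood--Paley blocks in $z$. For $j\geq1$ the spectrum of $b_j$ lies in $\{2^{j-1}\le|\xi|\le2^{j+1}\}$. We assume that the blocks are Borel functions and write
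$$
\|b\|_\alpha=\sup_{j\ge0}2^{j\alpha}\sup_{t,x,z}|b_j(t,x,z)|,\qquad b^n=b_0+\ldots+b_n .
$$
For a field $u$ the field $(t,x)\to b_j(t,x,u_t(x))$ is denoted by $b_j(u)$. For $\lambda\ge0$ let
$$
R_\lambda[F](t,x)=\int_0^te^{-\lambda(t-s)}P_{t-s}F_s(x)\,ds .
$$
The norm of $L^m(\Omega)$ is $\|\cdot\|_m$. For fields we use the notation
$$
|F|_\infty=\sup_{t,x}|F_t(x)|,\qquad \nm{F}=\sup_{t,x}\|F_t(x)\|_m,
$$
$$
[F]_m=\sup_{s<t,\;x}\frac{\|F_t(x)-P_{t-s}F_s(x)\|_m}{(t-s)^\kappa}.
$$

\begin{definition}\label{defsol}
Let $u_0$ be a bounded Borel function on $E$. A solution with drift $b$ and initial value $u_0$ is a field $u_t=P_tu_0+V_t+K_t$, where $K$ is continuous, adapted, and has two properties.

{\bf S1} (equation) $R_0[b^n(u)](t,x)\to K_t(x)$ in probability for all $(t,x)$.

{\bf S2} (regularity of the drift part) $[K]_m<\infty$ for all $m\ge2$.
\end{definition}

\begin{remark}
This is the notion of a regularized solution used in \cite{ABLM,BM}, where a condition of the form {\bf S2} specifies the class of uniqueness. Those papers require convergence for all smooth approximations of $b$, while {\bf S1} requires it for one. Hence our uniqueness statement covers their solutions. The solution we construct has the stronger property by part 3 of theorem \ref{thm1}.
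\end{remark}

For bounded measurable $b$, strong well-posedness of \eqref{she} is due to Gy\"ongy and Pardoux \cite{GP}. Athreya, Butkovsky, L\^e and Mytnik \cite{ABLM} extended it to $b\in\mathcal{C}^\alpha$ with $\alpha>-1$, and to some borderline drifts that include finite measures. They also constructed weak solutions for $\alpha>-3/2$. Butkovsky and Mytnik \cite{BM} proved weak uniqueness for $\alpha>-3/2$. To our knowledge, strong existence and pathwise uniqueness have remained open for $-3/2<\alpha\le-1$.

There is a similar gap for \eqref{sde}. In any dimension the equation is strongly well-posed for $\alpha>1-\frac1{2H}$ \cite{CG,GG}, and weakly well-posed for $\alpha>\alpha_0$ \cite{ART,GG,BM}. For additive equations in general, weak uniqueness does not imply pathwise uniqueness; see the recent examples of Hess-Childs and Rowan \cite{HR}. On the line, Bass and Chen \cite{BC} closed the gap for $H=1/2$ by a Markovian argument. For $H<1/2$, pathwise uniqueness was obtained in \cite{BM} for non-negative measures, and for general drifts in the part of the gap where $(1+\alpha H)(\alpha+\frac1{2H})>\frac12$.

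Our main result closes both gaps. The spaces $\mathcal{C}^\alpha$ decrease as $\alpha$ grows, so it is enough to consider $\alpha<0$.

\begin{theorem}\label{thm1}
Assume {\bf GN1--GN3}. Let $\alpha_0<\alpha<0$ and $\|b\|_\alpha<\infty$. Then the following holds for every bounded Borel $u_0$.
\begin{enumerate}
\item There exists a solution $u$ adapted to the completed filtration generated by $V$. Every solution coincides with $u$ almost surely.
\item Let $u^n$ be the classical mild solution with drift $b^n$. There are $\eta>0$ and $C$, independent of $u_0$, such that
$$
\sup_{t,x}\E|u^n_t(x)-u_t(x)|\le C2^{-n\eta}.
$$
\item Let $g^k$ be bounded Borel drifts, each Lipschitz in $z$ uniformly in $(t,x)$, with $\|g^k-b\|_\alpha\to0$. Then $|R_0[g^k(u)]-K|_\infty\to0$ in probability. The classical solutions with drifts $g^k$ converge to $u$ in $L^1(\Omega)$, uniformly in $(t,x)$.
\end{enumerate}
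\end{theorem}

For \eqref{sde} we can go further and solve the equation for all starting points at once. Flows for this equation were constructed in \cite{CG,GG} for $\alpha>1-\frac1{2H}$, where they are continuous in $x$. The results of \cite{Riabov,RR} on discontinuous flows require independent increments, which are absent for $H<1/2$.

Let $\Omega$ be the space of continuous functions $\omega:\R\to\R$ with $\omega(0)=0$, and let $\PP$ be the law of the two-sided fractional Brownian motion. Put $B_t(\omega)=\omega(t)$ and $\theta_h\omega=\omega(\cdot+h)-\omega(h)$.

\begin{definition}\cite[Def. 1.1.1]{Arnold}
A random dynamical system over $\theta$ is a jointly measurable map $\varphi:\R_+\times\Omega\times\R\to\R$ such that, for all $s,t\ge0$, $\omega\in\Omega$ and $x\in\R$,
$$
\varphi(0,\omega,x)=x,\qquad \varphi(t+s,\omega,x)=\varphi(t,\theta_s\omega,\varphi(s,\omega,x)).
$$
\end{definition}

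\begin{theorem}\label{thm2}
Let $H\le1/2$, and let $b\in\mathcal{C}^\alpha$, $\alpha>\alpha_0$, be independent of time. There exists a random dynamical system $\varphi$ over $\theta$ such that $\varphi(\cdot,\cdot,x)$ is the solution of \eqref{sde} started at $x$, for every $x$. For every $\omega$ it is continuous in $t$, and non-decreasing and right-continuous in $x$.
\end{theorem}

Our skeleton consists of the solutions with drifts $b^n\pm c_n$, where the constants $c_n$ tend to zero slowly. We show that any solution is trapped between the upper and the lower members of the skeleton. These members are ordered and differ by a small Cameron--Martin shift of the noise, so their distance tends to zero.

Apart from the use of \cite{Riabov} in section 4, three ideas are borrowed. The controlled process in lemma \ref{trap} is the generalized coupling of Kulik and Scheutzow \cite{KS}, which was brought to equations \eqref{she} and \eqref{sde} in \cite{BM}. There the control is removed by the Girsanov theorem, which gives information about laws. We bound it uniformly and remove it by comparison, which gives information about paths. Lemma \ref{block} is a one-scale form of L\^e's stochastic sewing \cite{Le}, with the time lag of \cite{Ger}. Deriving pathwise uniqueness from order and equality of laws is a classical device \cite{LG,GP}. None of the well-posedness results quoted above is used in the proofs.

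Section 2 contains the estimates on the drift. Theorem \ref{thm1} is proved in section 3 and theorem \ref{thm2} in section 4. Examples are given in section 5. The appendix shows that $\alpha_0$ cannot be lowered in part 3 of theorem \ref{thm1}. We do not treat the heat equation on the whole line.

\section{Averaging of the drift}

Fix $\alpha\in(\alpha_0,0)$ and set
$$
0<\gamma<\min\{\tfrac12,\alpha-\alpha_0\},\qquad \eta=\frac{\gamma}{8(1-\alpha)},\qquad m_0=\frac{(d+2)(2-\alpha)}{2\eta}.
$$
In this section $U$ is any measurable adapted field that satisfies {\bf GN2}, and $K,L$ are continuous adapted fields. Constants $C$ may depend on $m,\alpha,\gamma,H,c_0,E$ and on upper bounds for $T$ and $\|b\|_\alpha$. They do not depend otherwise on $U$.

We use two standard properties of the blocks \cite[Lemmas 2.1, 2.4]{BCD}. First,
\begin{equation}\label{bern}
|b_j|\le C2^{-j\alpha},\qquad |\partial_zb_j|\le C2^{j(1-\alpha)} .
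\end{equation}
Second, if $j\ge1$ and $\zeta$ is a centered Gaussian variable with variance $\sigma^2$, then
\begin{equation}\label{heat}
|\E b_j(t,x,z+\zeta)|\le C2^{-j\alpha}\exp(-c\,4^j\sigma^2).
\end{equation}
The operators $R_\lambda$ satisfy the resolvent identities
\begin{equation}\label{res}
R_\lambda=R_0(I-\lambda R_\lambda)=(I-\lambda R_\lambda)R_0,\qquad (I+\lambda R_0)^{-1}=I-\lambda R_\lambda ,
\end{equation}
and $\lambda R_\lambda$ is a contraction in the uniform norm. The bounds $|\nabla P_tf|\le Ct^{-1/2}\sup|f|$ and $|\partial_tP_tf|\le Ct^{-1}\sup|f|$ give the next inequality for $\lambda=0$, and \eqref{res} extends it to all $\lambda\ge0$:
\begin{equation}\label{hold}
|R_\lambda[F](t,x)-R_\lambda[F](t',x')|\le C|F|_\infty\big(|t-t'|^{1/2}+|x-x'|\big).
\end{equation}

\begin{lemma}\label{net}
Let $m\ge m_0$, $\lambda\ge0$, and let $F$ be a measurable random field with $|F|\le C2^{-j\alpha}$. Then
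$$
\sn{R_\lambda[F]}\le C2^{2j\eta}\nm{R_\lambda[F]}+C2^{-2j}.
$$
\end{lemma}

\begin{proof}
Take a net in $[0,T]\times E$ with mesh $2^{-j(2-\alpha)}$ in space and $2^{-2j(2-\alpha)}$ in time. It has at most $C2^{j(d+2)(2-\alpha)}\le C2^{2j\eta m}$ points. By \eqref{hold}, the supremum exceeds the maximum over the net by at most $C2^{-2j}$. The $m$-th power of the maximum is at most the sum of the $m$-th powers.
\end{proof}

Given $(t,x)$ and a Borel weight $k:[0,t]\to[0,1]$, write
$$
J[F]=\int_0^tk(s)P_{t-s}F_s(x)\,ds .
$$

\begin{lemma}\label{block}
Let $m\ge2$, $j\ge1$ and $\int_0^tk\le\tau$. Then
\begin{equation}\label{a}
\|J[b_j(U+K)]\|_m\le C2^{-j\gamma}\Big(2^{-j/2}\tau^{1/2}+\tau(1+[K]_m)\Big),
\end{equation}
\begin{multline}\label{b}
\|J[b_j(U+L)-b_j(U+K)]\|_m\\
\le C2^{-j\gamma}\Big(2^{j/2}\tau^{1/2}\nm{L-K}+\tau(1+[K]_m+[L]_m)\Big).
\end{multline}
\end{lemma}

\begin{proof}
Since $\alpha-1+\kappa/H=\alpha-\alpha_0>\gamma$, there is $\varepsilon\in(0,1)$ with $\alpha-1+\kappa(1-\varepsilon)/H\ge\gamma$. Put $h=2^{-j(1-\varepsilon)/H}$. As $h^{1/2}=h^\kappa h^{-H/2}\le h^\kappa2^{j/2}$, we have
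\begin{equation}\label{scale}
2^{j(1-\alpha)}h^\kappa\le2^{-j\gamma},\qquad 2^{-j\alpha}h^{1/2}\le2^{-j\gamma-j/2}.
\end{equation}
Let $A=C2^{-j\alpha}$ in the case of \eqref{a}, and $A=C2^{j(1-\alpha)}\nm{L-K}$ in the case of \eqref{b}. By \eqref{scale}, $A(h\tau)^{1/2}$ is bounded by the first term on the right-hand side of the corresponding inequality.

By \eqref{bern}, the times $s<h$ contribute at most $A\min\{h,\tau\}\le A(h\tau)^{1/2}$.

For $s\ge h$ replace $K_s$ by the $\F_{s-h}$-measurable field $\hat K_s=P_hK_{s-h}$, and do the same with $L$. By \eqref{bern} and \eqref{scale}, the replacement of $K$ costs at most
$$
C2^{j(1-\alpha)}h^\kappa[K]_m\tau\le C2^{-j\gamma}\tau[K]_m,
$$
and similarly for $L$.

It remains to estimate $\int_h^tk(s)G_s\,ds$. Here $G_s=P_{t-s}[b_j(s,\cdot,U_s+\hat K_s)](x)$ in the case of \eqref{a}, and $G_s$ is the difference of two such terms in the case of \eqref{b}. The variable $G_s$ is $\F_s$-measurable and $\|G_s\|_m\le A$. By {\bf GN2} and \eqref{heat},
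$$
|\E(G_s|\F_{s-h})|\le C2^{-j\alpha}\exp(-c\,2^{2j\varepsilon})\le C2^{-j\gamma}.
$$
Extend $k$ by zero beyond $t$ and write
$$
\int_h^tk(s)G_s\,ds=\int_0^h\sum_{i\ge1}k(a+ih)G_{a+ih}\,da .
$$
For fixed $a$ the variables $G_{a+ih}-\E(G_{a+ih}|\F_{a+(i-1)h})$ are martingale differences. By the inequalities of Burkholder and Minkowski, the $L^m$-norm of the sum is at most
$$
CA\Big(\sum_ik(a+ih)^2\Big)^{1/2}+C2^{-j\gamma}\sum_ik(a+ih).
$$
Integrate in $a$, and use the Cauchy--Schwarz inequality and $k^2\le k$. The result is at most $CA(h\tau)^{1/2}+C2^{-j\gamma}\tau$.
\end{proof}

Taking $k=1$ in \eqref{a} and applying lemma \ref{net}, we get
\begin{equation}\label{tail}
\sn{R_0[b_j(U+K)]}\le C(1+[K]_m)2^{-j\gamma/2},\qquad j\ge0,\ m\ge m_0 .
\end{equation}
(For $j=0$ this is immediate from \eqref{bern}.) The next lemma gives {\bf S2} uniformly in the approximation.

\begin{lemma}\label{apriori}
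Let $K=a+R_0[b^n(U+K)+g]$, where $a\in\R$ and $g$ is a measurable adapted field with $\nm{g}<\infty$, $m\geq 2$. Then $[K]_m\le C(1+\nm{g})$, with $C$ independent of $n$ and $a$.
\end{lemma}

\begin{proof}
We have $K_t(x)-P_{t-s}K_s(x)=J[b^n(U+K)+g]$ with $k=1_{[s,t]}$ and $\tau=t-s$. In particular $[K]_m<\infty$, because $b^n$ is bounded.

Fix an integer $j_0\geq 1$. The blocks with $j\le j_0$ or $2^{-j}\ge\tau^H$ are estimated by \eqref{bern}. They contribute at most $C(2^{-j_0\alpha}\tau+\tau^{1+\alpha H})$, and $1+\alpha H>\kappa$. The remaining blocks are estimated by \eqref{a}. They contribute at most $C\tau^{(1+H)/2}+C2^{-j_0\gamma}\tau(1+[K]_m)$. Hence
$$
[K]_m\le C2^{-j_0\alpha}+C2^{-j_0\gamma}[K]_m+C\nm{g}.
$$
Choose $j_0$ so large that the coefficient of $[K]_m$ on the right is at most $1/2$.
\end{proof}

The last lemma of this section compares two drifts over a time of order $2^{-n}$. Its point is that the error is smaller than $2^{-n}$, which is the effect of a unit constant force over the same time.

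\begin{lemma}\label{core}
Let $m\ge2$, $1\le n\le N<\infty$ and $\int_0^tk\le2\cdot2^{-n}$. Then
$$
\|J[b^n(U+L)-b^N(U+K)]\|_m\le C2^{-4n\eta}\Big(\nm{L-K}+2^{-n}(1+[K]_m+[L]_m)\Big).
$$
\end{lemma}

\begin{proof}
Put $n_1=\frac{n}{2(1-\alpha)}$, so that $n_1<n$ and $n_1\gamma=4n\eta$. We split the blocks into three groups.

By the Lipschitz bound in \eqref{bern}, the blocks with $j\le n_1$ contribute at most
$$
C2^{n_1(1-\alpha)}2^{-n}\nm{L-K}=C2^{-n/2}\nm{L-K}.
$$
By \eqref{b} and the inequality $\gamma<1/2$, the blocks with $n_1<j\le n$ contribute at most
$$
C2^{-n\gamma}\nm{L-K}+C2^{-n_1\gamma}2^{-n}(1+[K]_m+[L]_m).
$$
By \eqref{a}, the blocks with $n<j\le N$ contribute at most $C2^{-n\gamma}2^{-n}(1+[K]_m)$. Since $4\eta<\gamma<1/2$, the lemma follows.
\end{proof}

\section{Skeleton and strong solution}

Now let $U_t=P_tu_0+V_t$. Constants may also depend on the Cameron--Martin norm $\sigma$ of $\iota$, but not on $u_0$. For $c\in\R$ let $K^{n,c}$ be the solution of
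$$
K^{n,c}=R_0[b^n(U+K^{n,c})+c].
$$
It is given by Picard iteration, is a continuous function of $V$, and is adapted to the filtration of $V$. Note that $u^n=U+K^{n,0}$. Put
$$
c_n=2^{-n\eta}.
$$
The skeleton is the countable family $\{U+K^{n,\pm c_n}:n\ge1\}$.

\begin{lemma}\label{order}
\begin{enumerate}
\item Let $K^i=R_0[b^n(U+K^i)+g^i]$, $i=1,2$. If for some $\omega$ the fields $g^i$ are bounded and $g^1\le g^2$, then $K^1\le K^2$ for this $\omega$.
\item For $0\le c\le1$ and all $n,t,x$,
$$
\E\big|K^{n,c}_t(x)-K^{n,-c}_t(x)\big|\le Cc .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda$ be a Lipschitz constant of $b^n$ in $z$. By \eqref{res},
$$
K^i=R_\Lambda[b^n(U+K^i)+\Lambda K^i+g^i].
$$
The function $z\to b^n(t,x,z)+\Lambda z$ is non-decreasing and $2\Lambda$-Lipschitz. Therefore $(K^1-K^2)_+\le2\Lambda R_\Lambda[(K^1-K^2)_+]$, and Gronwall's lemma gives part 1.

Write $K^{n,0}_t(x)=\Psi(V)$. Since $R_0[c]=c\iota$, we have $K^{n,c}_t(x)=ct+\Psi(V+c\iota)$. By {\bf GN3} and the Cameron--Martin theorem, $\E\Psi(V+c\iota)=\E\Psi(V)Z_c$, where $Z_c$ has mean $1$ and variance $e^{c^2\sigma^2}-1$. Lemma \ref{apriori} gives $\|\Psi(V)\|_2\le C$ uniformly in $n$. Hence
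$$
|\E K^{n,c}_t(x)-\E K^{n,0}_t(x)|\le C|c|,\qquad |c|\le1 .
$$
By part 1 the difference in part 2 is non-negative, so its $L^1$-norm equals its mean.
\end{proof}

So the upper and the lower members of the skeleton approach each other. We now show that solutions lie between them. By \eqref{tail} and {\bf S1}, the drift part of any solution satisfies
\begin{equation}\label{series}
K=\sum_{j\le N}R_0[b_j(U+K)]
\end{equation}
with $N=\infty$, the series converging uniformly almost surely. The field $K^{N,0}$ satisfies \eqref{series} with finite $N$.

\begin{lemma}\label{trap}
Fix $m\geq m_0$. Let $K$ be a continuous adapted field that satisfies \eqref{series} with $1\le n\le N\le\infty$, and let $[K]_m\le M$. Then, outside an event of probability at most $C(1+M)^22^{-2n\eta}$,
\begin{equation}\label{sandwich}
K^{n,-c_n}-2^{-n}c_n\le K\le K^{n,c_n}+2^{-n}c_n\quad\mbox{on }[0,T]\times E .
\end{equation}
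Consequently,
\begin{equation}\label{rate}
\sup_{t,x}\E|K_t(x)-K^{n,0}_t(x)|\le C(1+M)^22^{-n\eta}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $n$ exceeds a constant, since bounded $n$ are covered by enlarging $C$. Put $\lambda=2^n$, and let $L$ be the continuous adapted solution of the Lipschitz equation
\begin{equation}\label{control}
L=R_0[b^n(U+L)+\lambda(K-L)].
\end{equation}
Denote $D=L-K$. Since $K_0=0$, we have $\nm{K}\le CM$. By \eqref{res}, $L=R_\lambda[b^n(U+L)+\lambda K]$, so $\nm{D}<\infty$. Lemma \ref{apriori} gives
\begin{equation}\label{Lreg}
[L]_m\le C(1+2^n\nm{D}).
\end{equation}
Subtract \eqref{series} from \eqref{control} and apply the bounded operator $I-\lambda R_\lambda$. This yields
\begin{equation}\label{D}
D=R_\lambda[b^n(U+L)-b^n(U+K)]-\sum_{n<j\le N}R_\lambda[b_j(U+K)].
\end{equation}
The weight $k(s)=e^{-\lambda(t-s)}$ has integral at most $2^{-n}$. Lemma \ref{core} (with Fatou's lemma if $N=\infty$) and \eqref{Lreg} imply
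$$
\nm{D}\le C2^{-4n\eta}\big(\nm{D}+2^{-n}(1+M)\big).
$$
For large $n$ the first term on the right is absorbed. Thus
$$
\nm{D}\le C(1+M)2^{-n(1+4\eta)},\qquad [L]_m\le C(1+M).
$$

Next we pass to the uniform norm. By lemma \ref{core} with $N=n$, the first term in \eqref{D} has $\nm{\cdot}$-norm at most $C(1+M)2^{-n(1+4\eta)}$. By \eqref{a}, the $j$-th term of the sum has $\nm{\cdot}$-norm at most $C(1+M)2^{-j\gamma-n}$. Apply lemma \ref{net} to each term and recall that $\gamma\ge8\eta$. We obtain
$$
\sn{\lambda D}\le C(1+M)2^{-2n\eta}.
$$
By Chebyshev's inequality, the event $\{|\lambda D|_\infty\le c_n\}$ fails with probability at most $C(1+M)^22^{-2n\eta}$. On this event the control $\lambda(K-L)$ in \eqref{control} takes values in $[-c_n,c_n]$. Lemma \ref{order} then gives $K^{n,-c_n}\le L\le K^{n,c_n}$. As $|D|_\infty\le2^{-n}c_n$, we arrive at \eqref{sandwich}.

The field $K^{n,0}$ also lies between $K^{n,-c_n}$ and $K^{n,c_n}$. So on the same event
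$$
|K-K^{n,0}|\le K^{n,c_n}-K^{n,-c_n}+2^{-n}c_n ,
$$
and the right-hand side has mean at most $Cc_n$ by lemma \ref{order}. On the complement use the Cauchy--Schwarz inequality and the bound $\|K_t(x)-K^{n,0}_t(x)\|_2\le C(1+M)$. This proves \eqref{rate}.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm1}]
{\it Uniqueness.} By \eqref{rate}, the drift part of any solution is the limit in $L^1$ of $K^{n,0}_t(x)$ at every point $(t,x)$. Two solutions therefore agree almost surely at each point, and by continuity at all points simultaneously.

{\it Existence.} Lemma \ref{apriori} gives $[K^{N,0}]_m\le C$. Applying \eqref{rate} to $K=K^{N,0}$, we get
\begin{equation}\label{cauchy}
\sup_{t,x}\E|K^{N,0}_t(x)-K^{n,0}_t(x)|\le C2^{-n\eta},\qquad N\ge n .
\end{equation}
Fix $j$. The fields $R_0[b_j(U+K^{N,0})]$ have a common deterministic modulus of continuity by \eqref{hold}, and they are Cauchy in $L^1$ at each point by \eqref{cauchy}. Hence they are Cauchy in $L^1(\Omega;C([0,T]\times E))$. By \eqref{tail}, the tails of the sums \eqref{series} are small in this space, uniformly in $N$.

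So $K^{N,0}$ converges in this space to a continuous field $K$, adapted to the completed filtration of $V$. Fatou's lemma gives $[K]_m\le C$ for every $m\geq2$, which is {\bf S2}. Passing to the limit term by term in \eqref{series} gives {\bf S1}. Part 2 follows from \eqref{cauchy}.

{\it Stability.} The blocks of $g^k$ sum to $g^k$ uniformly, so
$$
R_0[g^k(u)]-K=\sum_jR_0[(g^k-b)_j(u)].
$$
Apply \eqref{tail} to the drift $(g^k-b)/\|g^k-b\|_\alpha$. It shows that $\sn{R_0[g^k(u)]-K}\le C\|g^k-b\|_\alpha$.

The classical solution $v^k$ with drift $g^k$ satisfies definition \ref{defsol} for this drift. So part 2 applies to it, with a constant independent of $k$. For fixed $n$, Gronwall's lemma shows that the solutions with drifts $(g^k)^n$ and $b^n$ differ by at most $C_n\|g^k-b\|_\alpha$. Hence
$$
\sup_{t,x}\E|v^k_t(x)-u_t(x)|\le C2^{-n\eta}+C_n\|g^k-b\|_\alpha .
$$
Let $k\to\infty$ and then $n\to\infty$.
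\end{proof}

\begin{remark}
By the Borel--Cantelli lemma, \eqref{sandwich} holds for the solution for all $n\ge n_0(\omega)$. By lemma \ref{order}, at each point the width of the strip tends to zero almost surely. So the solution is the lower envelope of the upper half of the skeleton: for each $(t,x)$,
$$
u_t(x)=\inf_{n\ge n_0}\big(U_t(x)+K_t^{n,c_n}(x)+2^{-n}c_n\big)\quad\mbox{a.s.}
$$
\end{remark}

\section{Random dynamical system}

In this section we prove theorem \ref{thm2}. We may assume that $\alpha<0$. The space $\Omega$ carries the completed filtration $\F_t=\sigma(B_p-B_q:p,q\le t)$. For every $s$ the process $B_{s+t}-B_s$, $t\geq 0$, satisfies {\bf GN1--GN3} with respect to $(\F_{s+t})$, with constants independent of $s$ (section 5.2).

For every $\omega$ denote by $\phi^\pm_n(s,x;t)$, $t\geq s$, the solution of
$$
y_t=x+B_t-B_s+\int_s^t\big(b^n(y_q)\pm c_n\big)\,dq .
$$
These are flows of increasing maps. They are continuous in $(s,x,t,\omega)$, and replacing $\omega$ by $\theta_h\omega$ amounts to replacing $(s,t)$ by $(s+h,t+h)$. Put
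$$
\tau_n=2^{-n},\qquad \delta_n=c_n-c_{n+1},\qquad \varepsilon_n=\tfrac12\delta_n\tau_n,\qquad e_n=\sum_{k\ge n}\varepsilon_k .
$$
Note that $\varepsilon_n$ is a constant multiple of $2^{-n(1+\eta)}$.

\begin{definition}
The set $\Omega_0$ consists of all $\omega$ with the following property.

{\bf F} (separation of levels) For every integer $M$ there is $n_0$ such that, for all $n\ge n_0$, $-M\le s\le t\le M$, $|x|\le M$ and both signs,
$$
\pm\big(\phi^\pm_n(s,x\pm\varepsilon_n;t)-\phi^\pm_{n+1}(s,x;t)\big)\ge\varepsilon_n1_{\{t>s+\tau_n\}} .
$$
\end{definition}

The condition does not single out any time, so $\theta_h\Omega_0=\Omega_0$ for all $h$. By continuity it is enough to check it for rational $s,x,t$, so $\Omega_0$ is a Borel set. To find its probability we use a skeleton started from a grid.

\begin{lemma}\label{full}
$\PP(\Omega_0)=1$.
\end{lemma}

\begin{proof}
We consider the upper sign; the lower one is symmetric. Fix $(s,x)$ and apply section 2 with $T=2\tau_n$ and $U_t=x+B_{s+t}-B_s$. Define $L$ and $K$ by
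$$
U_t+L_t=\phi^+_n(s,x+\tfrac12\varepsilon_n;s+t),\qquad U_t+K_t=\phi^+_{n+1}(s,x;s+t).
$$
Then
$$
L_t-K_t=\tfrac12\varepsilon_n+\delta_nt+Z_t,\qquad Z=R_0[b^n(U+L)-b^{n+1}(U+K)].
$$
Lemma \ref{apriori} gives $[K]_m+[L]_m\le C$, and clearly $\nm{L-K}\le\nm{Z}+C\tau_n$. By lemma \ref{core}, $\nm{Z}\le C2^{-4n\eta}(\nm{Z}+\tau_n)$. Thus $\nm{Z}\le C2^{-n(1+4\eta)}$ for large $n$. By lemma \ref{net}, for every $m\geq m_0$,
$$
\sn{Z}\le C2^{-n(1+2\eta)},\qquad \PP\big(|Z|_\infty>\tfrac12\varepsilon_n\big)\le C2^{-n\eta m},
$$
uniformly in $(s,x)$.

Let $\ell_n=2^{-n(3-\alpha)}$, and let $\Gamma_n$ be the set of points $(s,x)\in(\ell_n\mathbb{Z})^2$ with $|s|,|x|\le2^{n(1-\alpha)}$. It has at most $C2^{n(8-4\alpha)}$ points. Take $m$ with $\eta m>9-4\alpha$. By the Borel--Cantelli lemma, almost surely for all large $n$ and all $(s,x)\in\Gamma_n$,
\begin{equation}\label{grid}
\phi^+_n(s,x+\tfrac12\varepsilon_n;t)-\phi^+_{n+1}(s,x;t)\ge\delta_n(t-s),\qquad s\le t\le s+2\tau_n .
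\end{equation}

Fix such an $\omega$ and an integer $M$. Let $z$ be a trajectory of $\phi^+_{n+1}$ started in $[-M,M]^2$, and let $y$ be a trajectory of $\phi^+_n$. Both drifts are bounded by $C2^{-n\alpha}$. Hence, for $n$ larger than a number that depends only on $\omega$ and $M$, we have $|z_t|\le2^{n(1-\alpha)}-1$ for $t\le M+1$. Moreover, $y-z$ changes by at most $C2^{-3n}\le\varepsilon_n/4$ during a time $\ell_n$.

Suppose that $y_s-z_s\ge\varepsilon_n$ at some time $s\in[-M,M]$. Let $s'$ be the first grid time not less than $s$. Then $y-z\ge\frac34\varepsilon_n$ on $[s,s']$. Since $\ell_n\le\varepsilon_n/4$ for large $n$, there is a point $(s',x')\in\Gamma_n$ with
$$
z_{s'}\le x',\qquad x'+\tfrac12\varepsilon_n\le y_{s'} .
$$
Monotonicity of the flows and \eqref{grid} give $y_t-z_t\ge\delta_n(t-s')$ on $[s',s'+2\tau_n]$. As $s'-s\le\tau_n/2$, it follows that $y\ge z$ on $[s,s+2\tau_n]$ and $y-z\ge\varepsilon_n$ on $[s+\tau_n,s+2\tau_n]$. Repeating the argument from the times $s+\tau_n$, $s+2\tau_n,\ldots$, we obtain {\bf F}.
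\end{proof}

For $\omega\in\Omega_0$ put $a^\pm_n(s,x;t)=\phi^\pm_n(s,x\pm e_n;t)$. Apply {\bf F} at the points $x\pm e_{n+1}$. On any bounded set of $(s,x,t)$, for all large $n$,
\begin{equation}\label{nested}
a^-_n\le a^-_{n+1}\le a^+_{n+1}\le a^+_n .
\end{equation}
So we can define the lower envelope
$$
\psi(s,x;t)=\lim_{n\to\infty}a^+_n(s,x;t).
$$

\begin{lemma}\label{flow}
Let $\omega\in\Omega_0$. Then $\psi$ is non-decreasing and right-continuous in $x$, continuous in $t$, and
$$
\psi(s,x;s)=x,\qquad \psi(s,\psi(r,x;s);t)=\psi(r,x;t),\quad r\le s\le t .
$$
\end{lemma}

\begin{proof}
As a function of $x$, $\psi$ is locally an infimum of continuous non-decreasing functions. Hence it is non-decreasing and right-continuous. The equality $\psi(s,x;s)=x$ holds because $e_n\to0$.

Let $r<s\le t$ and $y=\psi(r,x;s)$. By {\bf F}, $a^+_n(r,x;s)-a^+_{n+1}(r,x;s)\ge\varepsilon_n$ for all large $n$. Summing, we get $a^+_n(r,x;s)\ge y+e_n$. On the other hand, for any $y'>y$ we have $a^+_n(r,x;s)\le y'+e_n$ for large $n$. Apply the increasing map $\phi^+_n(s,\cdot\,;t)$ to these inequalities:
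$$
a^+_n(s,y;t)\le a^+_n(r,x;t)\le a^+_n(s,y';t).
$$
Let $n\to\infty$ and then $y'\downarrow y$. Right-continuity gives the flow property.

By \eqref{nested}, the trajectory $y_t=\psi(s,x;t)$ is bounded on bounded intervals. For $t_1\le t_2$ in such an interval, $y_{t_2}=\psi(t_1,y_{t_1};t_2)$ lies between $a^-_n(t_1,y_{t_1};t_2)$ and $a^+_n(t_1,y_{t_1};t_2)$. This holds for all $n\ge n_0$, where $n_0$ does not depend on $t_1,t_2$. Therefore
$$
|y_{t_2}-y_{t_1}-(B_{t_2}-B_{t_1})|\le e_n+C2^{-n\alpha}(t_2-t_1),\qquad n\ge n_0,
$$
and $y$ is continuous.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm2}]
Set $\varphi(t,\omega,x)=\psi(0,x;t)$ for $\omega\in\Omega_0$, and $\varphi(t,\omega,x)=x$ for $\omega\notin\Omega_0$. On $\Omega_0$ this map is a pointwise limit of continuous maps, so it is jointly measurable. The set $\Omega_0$ is invariant, and on it $\psi(s,x;s+t)=\varphi(t,\theta_s\omega,x)$. By lemma \ref{flow}, $\varphi$ is a random dynamical system with the stated regularity.

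Let $X^x$ be the solution of \eqref{sde} given by theorem \ref{thm1}. By part 2 of that theorem and lemma \ref{order},
\begin{equation}\label{ident}
\E|\phi^+_n(0,x;t)-X^x_t|\le C2^{-n\eta}
\end{equation}
uniformly in $x$. So $\phi^+_n(0,x;t)\to X^x_t$ almost surely. If $x'>x$, then $x\le x+e_n\le x'$ for large $n$, and hence
$$
X^x_t\le\varphi(t,\cdot,x)\le X^{x'}_t\quad\mbox{a.s.}
$$
The map $x\to\phi^+_n(0,x;t)$ is Lipschitz with a deterministic constant $C_n$. By \eqref{ident}, $\E|X^{x'}_t-X^x_t|\le C2^{-n\eta}+C_n|x'-x|$ for every $n$, so $X^{x'}_t\to X^x_t$ in $L^1$ as $x'\downarrow x$. Thus $\varphi(t,\cdot,x)=X^x_t$ almost surely. By continuity this holds for all $t$ simultaneously.
\end{proof}

\section{Examples}

\subsection{Stochastic heat equations}

Let $E$ be the circle or the interval, let $p_t$ be the kernel of $P_t$, and let $W$ be a space-time white noise with respect to $(\F_t)$. The field
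$$
V_t(x)=\int_0^t\int_Ep_{t-s}(x,y)\,W(ds,dy)
$$
has a continuous version, so {\bf GN1} holds. The part of this integral over $(s,t]$ is independent of $\F_s$. By the method of images $p_q(x,x)\ge(2\pi q)^{-1/2}$, so the variance of that part is
$$
\int_0^{t-s}p_{2q}(x,x)\,dq\ge\sqrt{(t-s)/\pi}.
$$
This is {\bf GN2} with $H=1/4$. Adding the constant $1$ to $\dot W$ adds $\iota$ to $V$, which gives {\bf GN3}. Here $\alpha_0=-3/2$ and $\kappa=5/8$.

\begin{corollary}
Let $b\in\mathcal{C}^\alpha$, $\alpha>-3/2$. For every bounded Borel initial value, equation \eqref{she} with periodic or Neumann boundary conditions has a strong solution. Pathwise uniqueness holds in the class of definition \ref{defsol}.
\end{corollary}

Only the spatially constant mode of the noise enters {\bf GN3}. So the theorem also applies to coloured noise in any dimension.

\begin{example}
Let $E=\mathbb{T}^d$, $d\geq1$. Let the noise be white in time and homogeneous in space, with spectral weights $q_k\asymp(1+|k|)^{\beta-d}$, $k\in\mathbb{Z}^d$, where $0<\beta<2$. The stochastic convolution $V$ is continuous by Kolmogorov's criterion. The variance in {\bf GN2} equals
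$$
\sum_kq_k\int_0^{t-s}e^{-4\pi^2|k|^2r}\,dr\asymp(t-s)^{1-\beta/2},
$$
so $H=(2-\beta)/4$. The zero mode of $V$ is a non-degenerate Brownian motion independent of the other modes, which gives {\bf GN3}. Hence the heat equation with this noise is strongly well-posed for $\alpha>\frac12-\frac2{2-\beta}$.
\end{example}

\subsection{Equations driven by a fractional Brownian motion}

Let $E$ be a point and $V=B$. Use the Mandelbrot--Van Ness representation
\begin{equation}\label{mvn}
B_t=a_H\int_\R\big((t-r)_+^{H-1/2}-(-r)_+^{H-1/2}\big)\,dw_r,
\end{equation}
where $w$ is a Wiener process with respect to the filtration. The part of the integral over $(s,t]$ has variance $a_H^2(t-s)^{2H}/(2H)$, which gives {\bf GN2}. For the smaller filtration of section 4 the conditional variance is at least as large. Independence of the remainder then follows from joint Gaussianity. Finally,
$$
\int_0^t(t-r)^{H-1/2}r^{1/2-H}\,dr
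$$
is a positive multiple of $t$, and $r^{1/2-H}\in L^2(0,T)$. This gives {\bf GN3}.

\begin{corollary}
For $H\le1/2$ and $b\in\mathcal{C}^\alpha$ with $\alpha>\frac12-\frac1{2H}$, equation \eqref{sde} has a strong solution. Pathwise uniqueness holds in the class of definition \ref{defsol}.
\end{corollary}

\section{Appendix. On the exponent $\alpha_0$}

We show that part 3 of theorem \ref{thm1} fails for every $\alpha<\alpha_0$ and every $H\le1/2$, already for $V=B$, $b=0$ and $u_0=0$. A related example for $H=1/2$ is due to Kremp and Perkowski \cite{KP}. Our example depends on time, and we do not know the optimal exponent for \eqref{she} with a time-independent drift.

For large $\xi$ put
$$
g(t,z)=A\cos(\xi z-\nu t),\qquad A=\xi^{-\alpha_0},\qquad\nu=\xi^{1/H}.
$$
Then $\|g\|_\alpha\le C\xi^{\alpha-\alpha_0}\to0$ as $\xi\to\infty$, for $\alpha<\alpha_0$. Let $K_t=\int_0^tg(s,B_s+K_s)\,ds$. We claim that
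\begin{equation}\label{ratchet}
\E K_t\to\frac t2\int_0^\infty e^{-v^{2H}/2}\sin v\,dv .
\end{equation}
The limit is positive for $t>0$, because $e^{-v^{2H}/2}$ is strictly decreasing. So the solutions do not converge in $L^1$ to the solution with zero drift.

Put $h=\xi^{-(1-\varepsilon)/H}$, with $\varepsilon>0$ so small that
$$
A^3\xi^2h^2=\xi^{\alpha_0+2\varepsilon/H}\to0 .
$$
Then $Ah\to0$, so the times $s<h$ can be neglected. For $s\ge h$ and $q\in[s-h,s]$, let $\chi_q=\xi(B_q+K_{s-h})-\nu q$. Since $|K_q-K_{s-h}|\le Ah$, Taylor's formula gives
$$
g(s,B_s+K_s)=A\cos\chi_s-A^2\xi\int_{s-h}^s\sin\chi_s\cos\chi_q\,dq+O(A^3\xi^2h^2).
$$
Write $2\sin\chi_s\cos\chi_q=\sin(\chi_s+\chi_q)+\sin(\chi_s-\chi_q)$. The kernels in \eqref{mvn} are non-negative for $r>s-h$. Hence both $B_s$ and $B_s+B_q$ have conditional variance at least $ch^{2H}$ given $\F_{s-h}$. It follows that $\E\cos\chi_s$ and $\E\sin(\chi_s+\chi_q)$ are $O(\exp(-c\xi^{2\varepsilon}))$. The difference $\chi_s-\chi_q$ does not involve $K$, and
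$$
\E\sin(\chi_s-\chi_q)=-e^{-\xi^2(s-q)^{2H}/2}\sin\big(\nu(s-q)\big).
$$
Therefore, uniformly in $s\geq h$,
$$
\E g(s,B_s+K_s)=\frac{A^2\xi}{2\nu}\int_0^{\nu h}e^{-v^{2H}/2}\sin v\,dv+o(1).
$$
Since $A^2\xi=\nu$ and $\nu h\to\infty$, this proves \eqref{ratchet}.

\end{document}
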